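\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lm}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{main}{Main Theorem}

\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}

\numberwithin{equation}{section}

\title[Neumann frequencies and volume]{On the Szeg\H{o}--Weinberger inequality for the $p-$Laplacian\\ in convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35P15, 35P30, 52A40, 49Q10}
\keywords{Szeg\H{o}--Weinberger inequality, convex sets, $p-$Laplacian, Cheeger constant, fencing problem}

\begin{document}

\begin{abstract}
For every $1\le p<+\infty$ and in all sufficiently high dimensions, we prove that balls uniquely maximize the first nontrivial Neumann eigenvalue of the $p-$Laplacian among convex sets of given volume. The inequality comes with an explicit remainder term. For $p=1$, this solves P\'olya's problem of the {\it longest shortest fence} in high dimension. We also show that flat fences are enough in this regime, which is known to be false in the plane.
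\end{abstract}

\maketitle
\begin{center}
\begin{minipage}{9cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Background}
Given $1\le p<+\infty$ and an open bounded convex set $\Omega\subset\mathbb{R}^N$, we study the optimal Poincar\'e constant
\[
\mu_p(\Omega):=\inf\left\{\frac{\displaystyle\int_\Omega|\nabla u|^p\,dx}{\displaystyle\min_{c\in\mathbb{R}}\int_\Omega|u-c|^p\,dx}\, :\, u\in W^{1,p}(\Omega)\mbox{ not constant}\right\}.
\]
For $p>1$ this is the {\it first nontrivial Neumann eigenvalue of the $p-$Laplacian}. For $p=1$ it is the {\it relative Cheeger constant}, i.e. the infimum of $P(E;\Omega)/\min\{|E|,|\Omega\setminus E|\}$ over the subsets $E$ of $\Omega$.

With Dirichlet conditions, volume alone gives no upper bound on the principal frequency. One has to bring in the perimeter or the Cheeger constant, as in Brasco's extension \cite{Br} of the inequalities of P\'olya and Buser, or else to change the affine position of the set. See \cite{DP} and \cite{CS} for recent progress in these two directions. With Neumann conditions, volume is enough. If $B$ is a ball with $|B|=|\Omega|$, the classical theorem of Szeg\H{o} \cite{Sz} and Weinberger \cite{We} gives the case $p=2$ of
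\begin{equation}
\label{SW}
\mu_p(\Omega)\le\mu_p(B).
\end{equation}
The validity of \eqref{SW} for $p\ne2$ is a well-known open problem, even for convex sets. To the best of our knowledge, the other known cases are the following:
\begin{itemize}
\item $p=1$, $N=2$ and $\Omega$ convex. This question of P\'olya \cite{Po} was answered by Esposito, Ferone, Kawohl, Nitsch and Trombetti \cite{EFKNT};
\item the limit $p=+\infty$, where \eqref{SW} reduces to the isodiametric inequality, see \cite{EKNT,RS}.
\end{itemize}
For general $p$, Brasco, Nitsch and Trombetti \cite{BNT} obtained a sharp upper bound on convex sets in terms of the diameter. They also studied the related shape optimization problem recalled in \cite[Remark 1.2]{Br}.

Weinberger's proof uses linearity twice. The eigenfunctions of the ball are explicit, and they span a space of dimension $N$, so that one choice of the origin makes all of them admissible in $\Omega$. Neither fact is available for $p\ne2$.

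\subsection{Main result}
We prove \eqref{SW} for convex sets and every $p$, provided the dimension is large. The remainder involves the {\it Fraenkel asymmetry}
\[
\mathcal{A}(\Omega)=\inf\left\{\frac{|\Omega\,\Delta\,B'|}{|\Omega|}\, :\, B'\mbox{ ball with }|B'|=|\Omega|\right\}.
\]

\begin{main}
For every $1\le p<+\infty$ there exists $N_0=N_0(p)$ with the following property. If $N\ge N_0$, $\Omega\subset\mathbb{R}^N$ is an open bounded convex set and $B$ is a ball with $|B|=|\Omega|$, then
\begin{equation}
\label{main}
\mu_p(\Omega)\le\left(1-\frac{\mathcal{A}(\Omega)^2}{40\,N}\right)\mu_p(B).
\end{equation}
In particular \eqref{SW} holds, with equality only if $\Omega$ is a ball.
\end{main}

For $p=2$, an estimate with the square of the asymmetry is due to Brasco and Pratelli \cite{BP}. We do not compute $N_0(p)$, and the theorem does not settle \eqref{SW} in low dimension or for general non-convex sets. Proposition \ref{prop:odd} contains a partial result which needs neither convexity nor a large dimension.

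The test functions are all the rotations of one eigenfunction of the ball, extended outside the ball as in \cite{We}. Averaging over rotations is a familiar device, see for example \cite{LS}. The argument has two parts.

First, the Pohozaev identity replaces the monotonicity properties of Bessel functions. It shows that, on average, passing from $B$ to $\Omega$ lowers the energy by a definite amount $g(\Omega)$.

Second, the test functions violate the orthogonality condition, and we estimate the cost of restoring it. The choice of the origin removes the contribution of the spherical harmonics of degree one. We show that the higher harmonics cost $o(1)\,g(\Omega)$ as $N\to\infty$, uniformly in $\Omega$. This step is inspired by the use of hypercontractivity on the sphere, as in \cite{KR}. We need no formula for the eigenfunction, and none of its symmetries.

\subsection{The case $p=1$}
P\'olya's question asks which convex set of given volume is the hardest to cut into two equal parts. In high dimension the answer is the ball, even if only flat cuts are allowed. We write $\omega_k$ for the volume of the unit ball of $\mathbb{R}^k$.

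\begin{teo}
\label{teo:fence}
There exists $N_0$ such that, for $N\ge N_0$, every open bounded convex set $\Omega\subset\mathbb{R}^N$ with $|\Omega|=\omega_N$ is divided into two parts of equal volume by a hyperplane $H$ satisfying
\[
\mathcal{H}^{N-1}(\Omega\cap H)\le\left(1-\frac{\mathcal{A}(\Omega)^2}{40\,N}\right)\omega_{N-1}.
\]
\end{teo}

\begin{oss}
A restriction on $N$ is necessary here. In the plane, the shortest bisecting chord is longest for the Auerbach triangle and not for the disc, see \cite{EFKNT}. For centrally symmetric sets, the bound $\omega_{N-1}$ follows in every dimension from Busemann's inequality \cite{Bu}.
\end{oss}

\subsection{Plan of the paper}
Section \ref{sec:prel} introduces the tools. Section \ref{sec:ball} contains dimension-free estimates for the eigenfunctions of the ball. The Main Theorem is proved in Section \ref{sec:proof} for $p>1$ and in Section \ref{sec:fence} for $p=1$. Section \ref{sec:odd} deals with symmetric sets. An elementary inequality is postponed to Appendix \ref{sec:A}, and the estimate on the higher harmonics to Appendix \ref{sec:B}.

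\section{Preliminaries}
\label{sec:prel}

\subsection{Notation}
From now on, $B_r$ is the ball of radius $r$ centered at the origin, $B=B_1$ and $S=\partial B$. We denote by $\sigma$ the uniform probability on $S$ and by $\|\cdot\|_a$ the norm of $L^a(S,\sigma)$. We normalize the Lebesgue measure by setting
\[
d\nu=\frac{dx}{\omega_N}=N\,r^{N-1}\,dr\,d\sigma(\xi),\qquad x=r\,\xi.
\]
The symbol $\mathbb{E}$ stands for the average over $R\in O(N)$ with respect to the Haar probability.

Positive constants $c,C$ depend only on $p$ and on the parameters we indicate, {\it never on $N$ or on $\Omega$}. By $\varepsilon_N$ we mean a quantity which depends only on $p$ and $N$ and tends to $0$ as $N\to\infty$. Recall that
\[
c\,\sqrt N\le\kappa_N:=\frac{\omega_{N-1}}{\omega_N}\le C\,\sqrt N.
\]

The measure $\nu$ on $B$ is the image of the uniform probability on $\mathbb{S}^{N+1}$ under an orthogonal projection. The Gaussian isoperimetric inequality on the sphere (see \cite{BL}) and the Coarea Formula thus give, for Lipschitz functions $w\ge0$ on $B$,
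\begin{equation}
\label{iso}
\int_B|\nabla w|\,d\nu\ge c\,\sqrt{N\log(1/\eta)}\,\int_B w\,d\nu,\qquad\mbox{if }\ \nu(\{w>0\})\le\eta\le\frac12.
\end{equation}

For $\psi\in C(\overline B)\cap W^{1,1}(B)$ we set
\[
V_\psi(\xi)=\int_0^1|\partial_r\psi(s\,\xi)|\,s^N\,ds,\qquad\mbox{so that}\qquad\|V_\psi\|_1\le\frac1N\int_B|\partial_r\psi|\,d\nu.
\]
By Fubini's Theorem and the inequality $s^N-r^N\le s^N(1-r^N)$, for a.e. $\xi\in S$ and every $0\le r\le1$ we have
\begin{equation}
\label{ray}
\left|\int_r^1N\,t^{N-1}\big(\psi(t\,\xi)-\psi(\xi)\big)\,dt\right|\le(1-r^N)\,V_\psi(\xi).
\end{equation}

\subsection{Spherical harmonics}
Let $N\ge3$. We denote by $f^{[k]}$ the projection of $f\in L^2(S)$ on the spherical harmonics of degree $k$. These form a space of dimension $d_k\ge\binom{N+k-2}{k}$. The following facts are classical, see \cite{Gr}. The Legendre polynomials in dimension $N$ are given by
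\begin{equation}
\label{laplace}
P_k(s)=\frac{1}{\mathcal{H}^{N-2}(\mathbb{S}^{N-2})}\int_{\mathbb{S}^{N-2}}\left(s+i\,\sqrt{1-s^2}\,\zeta_1\right)^k d\mathcal{H}^{N-2}(\zeta),\qquad |s|\le1.
\end{equation}
In particular $|P_k|\le1$, and $|P_k(s)|\le s^2+1/(N-1)$ for $k\ge2$. The addition formula gives
\begin{equation}
\label{addition}
\frac{\|f^{[k]}\|_2^2}{d_k}=\int_S\int_S P_k(\xi\cdot\xi')\,f(\xi)\,f(\xi')\,d\sigma\,d\sigma,
\end{equation}
and Schur's orthogonality relations give
\begin{equation}
\label{schur}
\mathbb{E}\left(\int_S f(\xi)\,\psi(R\,\xi)\,d\sigma\right)^2=\sum_{k\ge0}\frac{\|f^{[k]}\|_2^2\,\|\psi^{[k]}\|_2^2}{d_k}.
\end{equation}
We also use Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{Li}, in the form given by Beckner \cite{Be}. If $1<a\le2$ and $j=(N-1)(1-1/a)$, then
\begin{equation}
\label{beckner}
\sum_{k\ge1}\frac{\|f^{[k]}\|_2^2}{\gamma_k}\le\|f\|_a^2-\left(\int_S f\,d\sigma\right)^2,\qquad\mbox{where }\ \gamma_k=\prod_{i=0}^{k-1}\frac{N-1-j+i}{j+i}.
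\end{equation}

\subsection{Balanced sets}
\begin{defi}
An open bounded convex set $\Omega$ is {\it balanced} if
\[
\nu(\Omega)=1,\qquad 0\in\Omega\qquad\mbox{and}\qquad\int_\Omega\frac{x}{|x|}\,d\nu=0.
\]
\end{defi}
Every open bounded convex set is balanced after a dilation and a translation. Indeed, the integral of $(x-z)/|x-z|$ over $\Omega$ vanishes at a minimum point of $z\mapsto\int_\Omega|x-z|\,dx$. Such a point lies in $\Omega$, for otherwise $\Omega$ would be on one side of a hyperplane through it.

Let $\Omega$ be balanced, let $\rho$ be its radial function and set $m=\rho^N$. Then $m^{[0]}=1$ and $m^{[1]}=0$. We measure the distance from $\Omega$ to $B$ by two quantities. The first is
\[
g(\Omega)=\int_S G(m)\,d\sigma=\frac{N}{N-1}\left(1-\int_S\rho^{N-1}\,d\sigma\right)\in[0,2],\qquad\mbox{where }\ G(t)=\int_1^t\big(1-s^{-1/N}\big)\,ds\ge0.
\]
Since $G(1)=G'(1)=0$ and $G''(t)=t^{-1-1/N}/N$, we have $(1-t)_+^2\le2\,N\,G(t)$. Also, $\mathcal{A}(\Omega)\le2\,\nu(B\setminus\Omega)=2\,\|(1-m)_+\|_1$. Therefore
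\begin{equation}
\label{asym}
\frac{\mathcal{A}(\Omega)^2}{4}\le\|(1-m)_+\|_2^2\le2\,N\,g(\Omega).
\end{equation}
The second quantity is
\[
\Gamma(\Omega)=\sup_{k\ge2}\frac{\|m^{[k]}\|_2^2}{d_k}.
\]
By \eqref{schur}, for every $\psi\in L^2(S)$ we have
\begin{equation}
\label{fluct}
\mathbb{E}\left(\int_S(m(\xi)-1)\,\psi(R\,\xi)\,d\sigma\right)^2\le\Gamma(\Omega)\,\|\psi\|_2^2.
\end{equation}
The next result, proved in Appendix \ref{sec:B}, says that $\Gamma$ is negligible compared with $g$ for all serious competitors of the ball.

\begin{prop}
\label{prop:harm}
Let $N\ge3$ and $L\ge1$. Let $\Omega\subset\mathbb{R}^N$ be balanced and such that
\begin{equation}
\label{narrow}
\min_{t\in\mathbb{R}}\int_\Omega|x\cdot\theta-t|\,d\nu\le\frac{L}{\sqrt N},\qquad\mbox{for every }\theta\in S.
\end{equation}
Then $\Gamma(\Omega)\le C\,N^{-1/8}\,g(\Omega)$, with $C$ depending only on $L$.
\end{prop}

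\section{The eigenfunctions of the ball}
\label{sec:ball}

In this section $1<p<+\infty$, and $N$ is large in terms of $p$. In particular, $N\ge2\,p$. We write $\mu=\mu_p(B)$ and we fix any minimizer $F$, normalized by
\[
\int_B|F|^p\,d\nu=1,\qquad\int_B\phi\,d\nu=0,\qquad\mbox{where }\ \phi=|F|^{p-2}F.
\]
It satisfies
\begin{equation}
\label{weak}
\int_B|\nabla F|^{p-2}\,\nabla F\cdot\nabla v\,d\nu=\mu\int_B\phi\,v\,d\nu,\qquad\mbox{for every }v\in W^{1,p}(B).
\end{equation}
It is known that $F\in C^{1,\alpha}(\overline B)$, see \cite{Le,Lie}. Consequently $\partial_rF=0$ on $S$. We extend $F$ to a Lipschitz $C^1$ function on $\mathbb{R}^N$ by setting $F(x)=F(x/|x|)$ for $|x|>1$.

For $s>0$, we test \eqref{weak} with $\mathrm{sign}(F)\,((|F|+\eta)^s-\eta^s)$ and let $\eta\searrow0$. This gives
\begin{equation}
\label{cacc}
s\int_{B\cap\{F\ne0\}}|F|^{s-1}\,|\nabla F|^p\,d\nu=\mu\int_B|F|^{p-1+s}\,d\nu.
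\end{equation}

\begin{lm}[Moments]
\label{lm:moments}
We have $c\,\sqrt N\le\mu^{1/p}\le C\,\sqrt N$. Moreover, for every $t>0$,
\[
\int_B|F|^t\,d\nu+\int_S|F|^t\,d\sigma\le C(p,t).
\]
\end{lm}
\begin{proof}
The upper bound on $\mu$ follows from the test function $x_1$, since $\int_B|x_1|\,d\nu=2\,\kappa_N/(N+1)$. For the lower bound, subtract from $F$ a median and call $u$ the result. Then $\int_B|u|^p\,d\nu\ge1$, and it suffices to apply \eqref{iso} to $u_+^p$ and $u_-^p$ with $\eta=1/2$, followed by H\"older's inequality.

For the moments we may assume $t\ge p$. Let $w=|F|^t$. By H\"older's inequality and \eqref{cacc} with $s=t-p+1\ge1$,
\begin{equation}
\label{gradw}
\int_B|\nabla w|\,d\nu\le t\left(\int_B|F|^{t-p}\,|\nabla F|^p\,d\nu\right)^{\frac1p}\left(\int_Bw\,d\nu\right)^{1-\frac1p}\le C\,t\,\sqrt N\int_Bw\,d\nu.
\end{equation}
For $\lambda=\eta^{-t/p}$ we have $\nu(B\cap\{w>\lambda\})\le\eta$. If $\eta=\eta(p,t)$ is small enough, \eqref{iso} and \eqref{gradw} yield
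\[
\int_B(w-\lambda)_+\,d\nu\le\frac12\int_Bw\,d\nu,\qquad\mbox{hence}\qquad\int_Bw\,d\nu\le2\,\lambda.
\]
The bound on $S$ follows from \eqref{gradw} and \eqref{ray} with $r=0$.
\end{proof}

Let $\chi=|\partial_rF|/|\nabla F|\in[0,1]$, with $\chi=0$ where $\nabla F=0$. For $r>0$ we define the $C^1$ functions
\[
M(r)=\int_{B_r}|F|^p\,d\nu,\qquad W(r)=\int_{B_r}\left(\frac{|\nabla F|^p}{\mu}-|F|^p\right)d\nu,\qquad Q(r)=\int_{B_r}\frac{|\nabla F|^p}{\mu}\,\chi^2\,d\nu.
\]
Thus $M(1)=1$ and $W(1)=0$. We also set
\[
\beta=\int_S|F|^p\,d\sigma,\qquad\tau=\frac1\mu\int_S|\nabla F|^p\,d\sigma.
\]

\begin{lm}[Pohozaev identity]
\label{lm:poho}
We have $\tau=\beta-p/N$ and
\begin{align}
r\,W'(r)&=(N-p)\,W(r)-p\,M(r)+p\,r\,Q'(r),&&0<r\le1,\label{poho}\\
W(r)&\le p\,r^{N-p}\int_r^1s^{p-N-1}\,M(s)\,ds,&&0<r\le1,\label{inside}\\
W'(r)&=-p\,r^{N-1}-\tau\,N\,r^{N-1}\,(1-r^{-p}),&&r\ge1.\label{outside}
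\end{align}
\end{lm}
\begin{proof}
Take $X(x)=\zeta(|x|)\,x$ with $\zeta\in C_0^\infty((0,1))$, and compare $F$ with $F\circ(\mathrm{Id}+t\,X)^{-1}$. At $t=0$, the minimum over $c$ in the definition of $\mu$ is attained only at $c=0$. Hence the variation of $c$ does not contribute to the first derivative in $t$, and minimality gives
\[
\int_B\Big[(|\nabla F|^p-\mu\,|F|^p)\,\mathrm{div}\,X-p\,|\nabla F|^{p-2}\,(DX\,\nabla F)\cdot\nabla F\Big]\,d\nu=0.
\]
In polar coordinates this reads
\[
\int_0^1\Big[(N\,\zeta+r\,\zeta')\,W'-p\,\zeta\,(W'+M')-p\,r\,\zeta'\,Q'\Big]\,dr=0.
\]
So the two sides of \eqref{poho} differ by a constant, which is zero because both vanish as $r\to0$.

Since $Q'\ge0$, we get $(r^{p-N}W)'\ge-p\,r^{p-N-1}M$. Integration over $(r,1)$ gives \eqref{inside}. Since $Q'(1)=0$, we also get $N\,(\tau-\beta)=W'(1)=-p$. Finally, $W'(r)=N\,r^{N-1}(\tau\,r^{-p}-\beta)$ for $r\ge1$, which is \eqref{outside}.
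\end{proof}

The following estimate replaces the monotonicity argument of Weinberger.

\begin{prop}
\label{prop:gain}
For $N$ large we have $|\tau-1|\le C/\sqrt N$ and
\[
W(r)+\frac pN\,(r^N-1)\le-\frac12\,G(r^N),\qquad\mbox{for every }r>0.
\]
\end{prop}
\begin{proof}
Let $\eta=p\,\mu^{1/p}/N\le C/\sqrt N$. By H\"older's inequality, $\|V_\psi\|_1\le\eta$ for $\psi=|F|^p$. Integrating \eqref{ray} over $S$, we get
\[
\big|1-M(r)-\beta\,(1-r^N)\big|\le\eta\,(1-r^N),\qquad0\le r\le1.
\]
The choice $r=0$ gives $|\beta-1|\le\eta$, hence the bound on $\tau$. It also follows that
\begin{equation}
\label{M}
M(r)\le(1-2\,\eta)\,r^N+2\,\eta,\qquad0\le r\le1.
\end{equation}
Observe that, for every $r>0$,
\[
H(r):=N\int_1^rs^{N-1}(1-s^{-p})\,ds\ge N\int_1^rs^{N-1}(1-s^{-1})\,ds=G(r^N).
\]
For $r\ge1$, identity \eqref{outside} gives $W(r)+(p/N)(r^N-1)=-\tau\,H(r)$.

For $r<1$, we insert \eqref{M} in \eqref{inside} and obtain
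\[
W(r)\le(1-2\,\eta)\,(r^{N-p}-r^N)+2\,\eta\,p\,\frac{1-r^{N-p}}{N-p}.
\]
A direct computation shows that
\[
r^{N-p}-r^N+\frac pN\,(r^N-1)=-\frac{N-p}{N}\,H(r),\qquad p\,\frac{1-r^{N-p}}{N-p}+\frac pN\,(r^N-1)=\frac pN\,H(r).
\]
Therefore $W(r)+(p/N)(r^N-1)\le-(1-p/N-2\,\eta)\,H(r)$. Both $\tau$ and $1-p/N-2\,\eta$ exceed $1/2$ for $N$ large.
\end{proof}

We also need to know that $F$ varies slowly in the radial direction.

\begin{lm}[Radial derivatives]
\label{lm:radial}
Each of the functions $\psi=\phi$, $\psi=|F|^p$ and $\psi=|F|^{p+2}$ belongs to $W^{1,1}(B)$ and satisfies
\[
\|\psi\|_2\le C\qquad\mbox{and}\qquad\int_B|\partial_r\psi|\,d\nu\le\varepsilon_N\,\sqrt N.
\]
\end{lm}
\begin{proof}
The first bound is contained in Lemma \ref{lm:moments}. We divide the proof of the second into two steps.
\vskip.2cm\noindent
{\bf Step 1: $Q(1)\le C/\sqrt N$.} Let $\widetilde F(x)=F(x/|x|)$. Since $p<N$, this function belongs to $W^{1,p}(B)$, and
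\[
\int_B|\nabla\widetilde F|^p\,d\nu=\frac{N}{N-p}\,\tau\,\mu\le\left(1+\frac{C}{\sqrt N}\right)\mu.
\]
The difference $v=F-\widetilde F$ vanishes on $S$. An integration by parts along the radii gives
\[
N\int_B|v|^p\,d\nu\le p\int_B|v|^{p-1}\,|\partial_rF|\,d\nu,
\]
so the $L^p(B,\nu)$ norm of $v$ is at most $p\,\mu^{1/p}/N\le C/\sqrt N$. It follows that $\int_B\phi\,\widetilde F\,d\nu\ge1-C/\sqrt N$.

We now test \eqref{weak} with $\widetilde F$, whose gradient is orthogonal to $x$. With $p'=p/(p-1)$, we get
\[
\left(1-\frac{C}{\sqrt N}\right)\mu\le\left(\int_B|\nabla F|^p\,(1-\chi^2)^{\frac{p'}{2}}\,d\nu\right)^{\frac1{p'}}\left(\int_B|\nabla\widetilde F|^p\,d\nu\right)^{\frac1p}.
\]
Since $(1-\chi^2)^{p'/2}\le1-\chi^2/2$, this implies $(1-Q(1)/2)^{1/p'}\ge1-C/\sqrt N$. The claim follows.
\vskip.2cm\noindent
{\bf Step 2: conclusion.} By Step 1 and H\"older's inequality,
\[
\int_B|\partial_rF|^p\,d\nu=\int_B|\nabla F|^p\,\chi^p\,d\nu\le\mu\,Q(1)^{\min\{1,p/2\}}\le\varepsilon_N\,\mu.
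\]
Together with Lemma \ref{lm:moments}, this gives $\int_B|F|^{t-1}|\partial_rF|\,d\nu\le\varepsilon_N\sqrt N$ for every fixed $t\ge1$. Only the case $\psi=\phi$ with $1<p<2$ remains. Here we set
\[
\alpha=\frac{(p-1)^2}{2\,p}\in\left(0,\frac14\right),\qquad s=\frac{\alpha}{2-p+\alpha}\in(0,1),\qquad\mbox{so that}\quad(s-1)\left(\frac1p-\alpha\right)=p-2.
\]
On $\{F\ne0\}$ we have
\[
|F|^{p-2}\,|\nabla F|\,\chi\le\big(|\nabla F|^p\,\chi^2\big)^\alpha\,\big(|F|^{s-1}\,|\nabla F|^p\big)^{\frac1p-\alpha}.
\]
By H\"older's inequality and \eqref{cacc}, the integral of the right-hand side over $B\cap\{F\neq0\}$ is at most $C\,\mu^{1/p}\,Q(1)^\alpha\le\varepsilon_N\sqrt N$. The same computation with $1$ in place of $\chi$ shows that $|F|^{p-2}\,|\nabla F|$ is integrable on this set. Approximating $\phi$ by $\mathrm{sign}(F)\,(|F|^{p-1}-\eta)_+$, we see that $\phi\in W^{1,1}(B)$ and that the chain rule holds. This proves the lemma.
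\end{proof}

\section{Proof of the Main Theorem for $p>1$}
\label{sec:proof}

We may assume that $\Omega$ is balanced, and we write $g=g(\Omega)$. By \eqref{asym}, it is enough to show that
\begin{equation}
\label{goal}
\mu_p(\Omega)\le\left(1-\frac g5\right)\mu.
\end{equation}
Since $g\le2$, this is obvious if $\mu_p(\Omega)<\mu/2$. We thus assume $\mu_p(\Omega)\ge\mu/2$. Testing with linear functions and using Lemma \ref{lm:moments}, we get
\[
\min_{t\in\mathbb{R}}\int_\Omega|x\cdot\theta-t|\,d\nu\le\mu_p(\Omega)^{-\frac1p}\le\frac{C}{\sqrt N},\qquad\mbox{for every }\theta\in S.
\]
Proposition \ref{prop:harm} then gives
\begin{equation}
\label{small}
\Gamma(\Omega)\le\varepsilon_N\,g.
\end{equation}
For $R\in O(N)$ we use the test function $u_R(x)=F(R\,x)$, and we set
\[
Y=\mathbb{E}\int_\Omega|u_R|^p\,d\nu,\qquad\Lambda(R)=\int_\Omega|u_R|^p\,d\nu-\min_{c\in\mathbb{R}}\int_\Omega|u_R-c|^p\,d\nu.
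\]
By the definition of $\mu_p(\Omega)$,
\begin{equation}
\label{rayleigh}
\mu_p(\Omega)\,\big(Y-\mathbb{E}\,\Lambda\big)\le\mathbb{E}\int_\Omega|\nabla u_R|^p\,d\nu.
\end{equation}
\vskip.2cm\noindent
{\bf Part 1: the energy.} Averaging over $R$ replaces an integrand by its spherical means. Using polar coordinates, Proposition \ref{prop:gain} and $\int_S(\rho^N-1)\,d\sigma=0$, we obtain
\begin{equation}
\label{energy}
\frac1\mu\,\mathbb{E}\int_\Omega|\nabla u_R|^p\,d\nu=Y+\int_SW(\rho)\,d\sigma\le Y-\frac g2.
\end{equation}
\vskip.2cm\noindent
{\bf Part 2: the fluctuations.} Let $\psi$ be one of the three functions of Lemma \ref{lm:radial}. It is constant along the radii outside $B$. Set
\[
X_\psi(R)=\int_\Omega\psi(R\,x)\,d\nu-\int_B\psi\,d\nu=\int_S\int_1^{\rho(\xi)}N\,r^{N-1}\,\psi(r\,R\,\xi)\,dr\,d\sigma.
\]
By \eqref{ray}, we can write
\[
X_\psi(R)=\int_S(m(\xi)-1)\,\psi(R\,\xi)\,d\sigma+e(R),\qquad|e(R)|\le\int_S\big(1-m(R^{-1}\xi)\big)_+\,V_\psi(\xi)\,d\sigma.
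\]
Minkowski's inequality, \eqref{asym} and Lemma \ref{lm:radial} give
\[
\mathbb{E}\,e^2\le\|(1-m)_+\|_2^2\,\|V_\psi\|_1^2\le2\,N\,g\,\frac{\varepsilon_N^2}{N}.
\]
The other term is estimated by \eqref{fluct}, \eqref{small} and Lemma \ref{lm:radial}. Altogether,
\begin{equation}
\label{X}
\mathbb{E}\,X_\psi^2\le\varepsilon_N\,g.
\end{equation}
\vskip.2cm\noindent
{\bf Part 3: conclusion.} Let $X_0$, $X_1$ and $X_2$ correspond to $\psi=\phi$, $\psi=|F|^p$ and $\psi=|F|^{p+2}$, respectively. Then
\[
\int_\Omega|u_R|^{p-2}u_R\,d\nu=X_0,\qquad\int_\Omega|u_R|^p\,d\nu=1+X_1,\qquad\int_\Omega|u_R|^{p+2}\,d\nu\le C+X_2.
\]
If $|X_1|\le1/2$ and $|X_2|\le1$, Lemma \ref{lm:center} gives $\Lambda\le C\,X_0^2$. In the other case, we simply use
\[
\Lambda\le1+|X_1|\le6\,(X_1^2+X_2^2).
\]
By \eqref{X}, it follows that $\mathbb{E}\,\Lambda\le\varepsilon_N\,g$ and $|Y-1|=|\mathbb{E}\,X_1|\le\varepsilon_N$. For $N\ge N_0(p)$ we thus have
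\[
\mathbb{E}\,\Lambda\le\frac g4\qquad\mbox{and}\qquad\frac34\le Y\le\frac54.
\]
In particular $Y-g/4>0$. Now \eqref{rayleigh} and \eqref{energy} yield
\[
\frac{\mu_p(\Omega)}{\mu}\le\frac{Y-g/2}{Y-g/4}\le1-\frac{g}{4\,Y}\le1-\frac g5,
\]
which is \eqref{goal}. $\hfill\square$

\section{Flat fences and the case $p=1$}
\label{sec:fence}

It is classical that $\mu_1(B)=2\,\kappa_N$, the optimal cut being an equatorial disc, see \cite{BS}. If $|\Omega|=\omega_N$ and $H$ bisects $\Omega$, then $\mu_1(\Omega)\le2\,\mathcal{H}^{N-1}(\Omega\cap H)/\omega_N$. The case $p=1$ of the Main Theorem is therefore a consequence of Theorem \ref{teo:fence}.

\begin{proof}[Proof of Theorem \ref{teo:fence}]
We may assume that $\Omega$ has smooth boundary. Indeed, when convex sets converge in the Hausdorff distance, their asymmetries converge, and a subsequence of bisecting hyperplanes converges to a bisecting hyperplane, together with the areas of the sections. We may also assume that $\Omega$ is balanced, and we write $g=g(\Omega)$.

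Let $\ell\,\omega_{N-1}$ be the least area of a bisecting hyperplane section. As in Section \ref{sec:proof}, it is enough to prove $\ell\le1-g/5$, under the assumption $\ell\ge1/2$.
\vskip.2cm\noindent
{\bf Step 1: a one-dimensional estimate.} For $\theta\in S$, let $f_\theta$ be the density of $x\cdot\theta$ under the restriction of $\nu$ to $\Omega$, and let $\Phi_\theta$ be its distribution function. We set
\[
a(\theta)=\frac{f_\theta(0)}{\kappa_N},\qquad b(\theta)=\frac{f_\theta'(0)}{\kappa_N^2},\qquad\delta(\theta)=1-2\,\Phi_\theta(0)=\int_Sm(\xi)\,\mathrm{sign}(\xi\cdot\theta)\,d\sigma.
\]
By the Brunn--Minkowski inequality, $f_\theta$ is log-concave. As in \cite{Bo}, we use the function $I=f_\theta\circ\Phi_\theta^{-1}$. It is concave on $(0,1)$, because $I'=(\log f_\theta)'\circ\Phi_\theta^{-1}$. Since $I\ge0$ and $I(1/2)\ge\ell\,\kappa_N$, we have
\begin{equation}
\label{profile}
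I(v)\ge2\,\ell\,\kappa_N\,\min\{v,1-v\}.
\end{equation}
If $t$ is the median of $x\cdot\theta$, then
\[
\int_\Omega|x\cdot\theta-t|\,d\nu=\int_0^1\frac{\min\{v,1-v\}}{I(v)}\,dv\le\frac1{\kappa_N}.
\]
Thus Proposition \ref{prop:harm} applies. By \eqref{fluct} with $\psi(\xi)=\mathrm{sign}(\xi_1)$, we get
\begin{equation}
\label{delta}
\|\delta\|_2^2\le\Gamma(\Omega)\le C\,N^{-1/8}\,g.
\end{equation}

At $v=\Phi_\theta(0)$, inequality \eqref{profile} reads $a\ge\ell\,(1-|\delta|)$. If $|\delta|>1/2$, this implies $a\ge\ell\,(1-2\,\delta^2)$. If $|\delta|\le1/2$, it implies $a\ge1/4$, and the tangent line to $I$ at $\Phi_\theta(0)$ gives
\[
\ell\le a+\frac{b\,\delta}{2\,a}\le a+2\,|b|\,|\delta|.
\]
In both cases $\ell\,(1-2\,\delta^2)\le a+2\,|b|\,|\delta|$. Now $a(\theta)$ is the average of $\rho^{N-1}$ over $S\cap\theta^\perp$, so $\int_Sa\,d\sigma=\int_S\rho^{N-1}\,d\sigma$. Integrating in $\theta$, we obtain
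\begin{equation}
\label{ell}
\ell\,\big(1-2\,\|\delta\|_2^2\big)\le1-\frac{N-1}{N}\,g+2\,\|b\|_2\,\|\delta\|_2.
\end{equation}
\vskip.2cm\noindent
{\bf Step 2: $\|b\|_2^2\le C\,g$.} For small $t$, let $\rho_t(\xi)$, with $\xi\in S\cap\theta^\perp$, be the radial function of the section $\Omega\cap\{x\cdot\theta=t\}$ with respect to the point $t\,\theta$. Since $\rho_t(\xi)\,\xi+t\,\theta\in\partial\Omega$, its derivative at $t=0$ is $\partial_\theta\rho(\xi)/\rho(\xi)$. It follows that $f_\theta'(0)$ equals $\kappa_N\,(N-1)/(N-2)$ times the average of $\partial_\theta h$ over $S\cap\theta^\perp$, where $h=\rho^{N-2}$.

The average of $h^{[k]}$ over $S\cap\{\xi\cdot\theta=s\}$ is $P_k(s)\,h^{[k]}(\theta)$. Differentiating at $s=0$, we get
\[
b=\frac{N-1}{(N-2)\,\kappa_N}\sum_{k\ \mathrm{odd}}P_k'(0)\,h^{[k]}.
\]
By \eqref{laplace} we have $P_1'(0)=1$ and, for odd $k$,
\[
|P_{k+2}'(0)|=\frac{k+2}{N+k-2}\,|P_k'(0)|.
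\]
We use \eqref{beckner} with exponent $N/(N-2)$, so that $j=2-\eta$ with $\eta=2/N$. For $N\ge8$ we have
\[
\frac{\gamma_{k+2}}{\gamma_k}=\frac{(N+k-3+\eta)\,(N+k-2+\eta)}{(k+2-\eta)\,(k+3-\eta)}\le\left(\frac{N+k-2}{k+2}\right)^2.
\]
Hence $P_k'(0)^2\,\gamma_k\le\gamma_1=(N-2)/2$ for every odd $k$. Moreover $\|h\|_{N/(N-2)}=1$, and the Cauchy--Schwarz inequality gives $\int_Sh\,d\sigma\ge(\int_S\rho^{N-1}\,d\sigma)^2$. Therefore
\[
\|b\|_2^2\le\frac{C\,N}{\kappa_N^2}\left(1-\left(\int_S\rho^{N-1}\,d\sigma\right)^4\right)\le C\,g.
\]
\vskip.2cm\noindent
{\bf Step 3: conclusion.} We insert Step 2 and \eqref{delta} in \eqref{ell}. For $N$ large we get $\ell\,(1-g/4)\le1-g/2$, and thus $\ell\le1-g/4$.
\end{proof}

\section{Symmetric sets in low dimension}
\label{sec:odd}

The large dimension served to control the failure of the orthogonality condition, and to obtain \eqref{M}. Both difficulties disappear for odd functions. For an open bounded set with $\Omega=-\Omega$, define
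\[
\mu_p^{\rm odd}(\Omega)=\inf\left\{\frac{\int_\Omega|\nabla u|^p\,dx}{\int_\Omega|u|^p\,dx}\, :\, u\in W^{1,p}(\Omega)\setminus\{0\}\mbox{ odd}\right\}\ge\mu_p(\Omega).
\]

\begin{prop}
\label{prop:odd}
Let $N\ge2$ and $1<p\le N$. Let $\Omega\subset\mathbb{R}^N$ be an open bounded set with $\Omega=-\Omega$ and $|\Omega|=|B|$. Then $\mu_p^{\rm odd}(\Omega)\le\mu_p^{\rm odd}(B)$, and the inequality is strict unless $|\Omega\,\Delta\,B|=0$.
\end{prop}
\begin{proof}
Let now $\mu=\mu_p^{\rm odd}(B)$ and let $F$ be a normalized odd minimizer. It solves \eqref{weak}, since both sides vanish for even test functions. We extend $F$ and define $M,W,Q,\beta,\tau$ as before. The proof of Lemma \ref{lm:poho} does not need $N$ to be large, and its variations preserve oddness, so the lemma still holds. We have $\tau>0$. Otherwise $F$ would be constant and odd on $S$, which gives $\beta=0$ and contradicts $\tau=\beta-p/N$.

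For $r<1$, the function $F(r\,\cdot)$ is odd on $B$. Hence $W(r)\ge(r^{-p}-1)\,M(r)\ge0$. Together with \eqref{inside}, this gives
\[
\frac{M(r)}{r^N}\le\frac{J(r)}{1-r^p},\qquad\mbox{where }\ J(r)=p\int_r^1s^{p-N-1}\,M(s)\,ds.
\]
This inequality says exactly that $J(r)/(1-r^p)$ has non-negative derivative. Its limit as $r\nearrow1$ is $1$, so $M(r)\le r^N$. Since $p\le N$, identity \eqref{poho} now gives $W'(r)\ge-p\,r^{N-1}$ for $r\le1$. By \eqref{outside}, we have $W'(r)<-p\,r^{N-1}$ for $r>1$.

The spherical mean $\mathcal{E}(r)=W'(r)/(N\,r^{N-1})$ is thus at least $-p/N$ in $B$, and smaller than $-p/N$ outside $\overline B$. As $W(1)=0$ and $\nu(\Omega\setminus B)=\nu(B\setminus\Omega)$, the odd functions $u_R(x)=F(R\,x)$ satisfy
\[
\mathbb{E}\int_\Omega\left(\frac{|\nabla u_R|^p}{\mu}-|u_R|^p\right)d\nu=\int_{\Omega\setminus B}\mathcal{E}(|x|)\,d\nu-\int_{B\setminus\Omega}\mathcal{E}(|x|)\,d\nu\le0.
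\]
The inequality is strict if $|\Omega\,\Delta\,B|>0$, and then some $u_R$ has Rayleigh quotient smaller than $\mu$. If $|\Omega\,\Delta\,B|=0$, the quotient of $F$ equals $\mu$.
\end{proof}

\begin{oss}
For $1<p\le N$, inequality \eqref{SW} therefore holds for all centrally symmetric sets whenever $\mu_p(B)$ is attained by an odd function. We do not study this last property here.
\end{oss}

\appendix

\section{The cost of the orthogonality condition}
\label{sec:A}

\begin{lm}
\label{lm:center}
Let $1<p<+\infty$ and $K\ge1$. Let $u$ be a bounded measurable function on a probability space, such that $1/2\le\int|u|^p\le2$ and $\int|u|^{p+2}\le K$. Then
\[
\min_{t\in\mathbb{R}}\int|u-t|^p\ge\int|u|^p-C(p,K)\left(\int|u|^{p-2}u\right)^2.
\]
\end{lm}
\begin{proof}
For $s\in\mathbb{R}$ and $t\ne0$ we have
\[
|s-t|^p\ge|s|^p-p\,t\,|s|^{p-2}s+c_p\,t^2\,(|s|+|t|)^{p-2}.
\]
By homogeneity, it suffices to check this when $|s|+|t|=1$. There it follows from strict convexity if $t$ is away from $0$, and from Taylor's formula if $t$ is close to $0$.

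Let $t$ be the minimum point, which we may assume to be non-zero. The triangle inequality gives $|t|\le2\,(\int|u|^p)^{1/p}\le4$. If $p<2$, Jensen's inequality gives $\int(|u|+|t|)^{p-2}\ge6^{p-2}$. If $p\ge2$, the Cauchy--Schwarz inequality gives
\[
\int(|u|+|t|)^{p-2}\ge\int|u|^{p-2}\ge\frac{(\int|u|^p)^2}{\int|u|^{p+2}}\ge\frac1{4\,K}.
\]
In both cases
\[
\int|u-t|^p\ge\int|u|^p-p\,t\int|u|^{p-2}u+c(p,K)\,t^2,
\]
and we conclude by Young's inequality.
\end{proof}

\section{Higher harmonics of convex sets}
\label{sec:B}

We write $g=g(\Omega)$ and $\Gamma=\Gamma(\Omega)$. Proposition \ref{prop:harm} follows by combining two estimates.

\begin{lm}
\label{lm:B1}
If $N\ge3$ and $\Omega$ is balanced, then $\Gamma\le C\,(g^{4/3}+g/N)$, with $C$ an absolute constant.
\end{lm}
\begin{proof}
By \eqref{addition} we have $\Gamma\le1$, and $g=0$ forces $m=1$. We may thus assume $0<g<1$. Set
\[
j=\min\left\{g^{-\frac13},\frac{N-1}{2}\right\}\ge1,\qquad a=\frac{N-1}{N-1-j},\qquad\widetilde m=\min\{m,e^{N/j}\}.
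\]
Observe that $j\,g\le1$, $a\le2$ and $a-1\le3\,j/N$.

For $t\ge e^{N/j}$ we have $G'(t)\ge1-e^{-1/j}\ge1/(2\,j)$. Hence $m-\widetilde m\le2\,j\,G(m)$, and by \eqref{addition}
\begin{equation}
\label{tail}
\|m-\widetilde m\|_1\le2\,j\,g,\qquad\frac{\|(m-\widetilde m)^{[k]}\|_2^2}{d_k}\le4\,j^2\,g^2.
\end{equation}
For $0<t\le e^{N/j}$ we have
\[
\frac{(t^a)''}{G''(t)}=N\,a\,(a-1)\,t^{a-1+\frac1N}\le6\,e^4\,j,\qquad\mbox{hence}\qquad t^a\le1+a\,(t-1)+6\,e^4\,j\,G(t).
\]
Since $\int_S\widetilde m\,d\sigma\le1$ and $G(\widetilde m)\le G(m)$, we get $\int_S\widetilde m^a\,d\sigma\le1+C\,j\,g$. Together with \eqref{tail} and $j\,g\le1$, this gives
\[
\|\widetilde m\|_a^2-\left(\int_S\widetilde m\,d\sigma\right)^2\le C\,j\,g.
\]
We now apply \eqref{beckner}. The lower bound on $d_k$ shows that, for $k\ge2$,
\[
\frac{\gamma_k}{d_k}\le\frac{k!}{j\,(j+1)\cdots(j+k-1)}\le\frac{2}{j\,(j+1)}.
\]
Therefore $\|\widetilde m^{[k]}\|_2^2/d_k\le C\,g/j$. Recalling \eqref{tail}, we obtain $\Gamma\le C\,(g/j+j^2g^2)$. The conclusion follows from the choice of $j$.
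\end{proof}

\begin{lm}
\label{lm:B2}
If $N\ge3$ and $\Omega$ is balanced and satisfies \eqref{narrow} with $L\ge1$, then $\Gamma\le C\,L/\sqrt N$, with $C$ an absolute constant.
\end{lm}
\begin{proof}
By \eqref{addition} and the bound $|P_k(s)|\le|s|+1/(N-1)$ for $k\ge2$, we have
\[
\Gamma\le\frac1{N-1}+\sup_{\theta\in S}\int_\Omega\frac{|x\cdot\theta|}{|x|}\,d\nu.
\]
Fix $\theta$ and let $t$ be optimal in \eqref{narrow}. Replacing $\theta$ by $-\theta$ if necessary, we may assume $t\ge0$. Then $(x\cdot\theta)_-\le|x\cdot\theta-t|$. Since $\Omega$ is balanced,
\[
\int_\Omega\frac{|x\cdot\theta|}{|x|}\,d\nu=2\int_\Omega\frac{(x\cdot\theta)_-}{|x|}\,d\nu\le2\,\nu(B_{1/2})+4\int_\Omega|x\cdot\theta-t|\,d\nu\le2^{1-N}+\frac{4\,L}{\sqrt N}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:harm}]
By Lemma \ref{lm:B1}, either $\Gamma\le C\,g/N$ or $\Gamma\le C\,g^{4/3}$. In the first case we are done. In the second, Lemma \ref{lm:B2} gives
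\[
\Gamma=\Gamma^{\frac34}\,\Gamma^{\frac14}\le C\,g\,L^{\frac14}\,N^{-\frac18}.\qedhere
\]
\end{proof}

\end{document}
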